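\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[a4paper,margin=3.1cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[On uniqueness of viscosity solutions]{On uniqueness of viscosity solutions of subelliptic $p$-Laplace and $\infty$-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

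\begin{abstract}
Viscosity solutions of the Dirichlet problem for the subelliptic $p$-Laplace equation are shown to be unique for every system of H\"ormander vector fields and every $2\leq p\leq\infty$. For finite $p$ they coincide with the continuous weak solutions. For $p=\infty$ they coincide with the functions satisfying comparison with Carnot--Carath\'eodory cones. This extends Jensen's theorem, and the case $p\geq2$ of the Juutinen--Lindqvist--Manfredi theorem, from Carnot groups and some special systems to all H\"ormander systems. The vector fields need only be of class $C^1$. An example with polynomial coefficients shows that the Lipschitz-type condition on the fields cannot be replaced by smoothness of the equation.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The Dirichlet problem for the subelliptic $p$-Laplace equation in a bounded open set $\Omega\subset\R^n$ reads
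\begin{equation}\label{DP}
\begin{array}{rll}
\Delta_{X,p}\,u=f & \text{in} & \Omega,\\
u=u_0 & \text{on} & \partial\Omega.
\end{array}
\tag{DP}
\end{equation}
Here $X_1,\dots,X_m$ are vector fields on $\R^n$, $Xu=(X_1u,\dots,X_mu)$, and
\[
\Delta_{X,p}\,u=\sum_{i=1}^m\dv\big(|Xu|^{p-2}(X_iu)\,X_i\big),\qquad
\Delta_{X,\infty}\,u=\sum_{i,j=1}^m X_iu\;X_ju\;X_iX_ju .
\]
Throughout the paper $2\leq p\leq\infty$, $f\in C(\Omega)$, and $f=0$ when $p=\infty$. We denote by $\sigma(x)$ the $m\times n$ matrix with rows $X_i(x)$, so that $Xu=\sigma Du$.

Both operators come from the calculus of variations. The first is associated with the integral of $|Xu|^p$. The second is associated with optimal Lipschitz extensions for the Carnot--Carath\'eodory distance
\[
d(x,y)=\inf\big\{\,T\geq0\;:\;\dot\gamma=\sigma(\gamma)^{\top}h,\;\;|h|\leq1,\;\;\gamma(0)=x,\;\;\gamma(T)=y\,\big\}.
\]
We call $\gamma$ a \emph{horizontal curve} and the measurable function $h$ its \emph{control}. Each variational problem has its own notion of solution.

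\begin{Def}\label{def-var}
Let $u\in C(\Omega)$.
\begin{enumerate}
\item[\textbf{(i)}] For $p<\infty$, $u$ is a \emph{weak subsolution} if the distribution $Xu$ belongs to $L^p_\loc(\Omega)$ and
\begin{equation}\label{weak}
\int_\Omega\big(|Xu|^{p-2}Xu\cdot X\zeta+f\zeta\big)\,dx\leq0\qquad\text{for all }\;0\leq\zeta\in C_c^\infty(\Omega).
\end{equation}
\item[\textbf{(ii)}] $u$ satisfies \emph{comparison with cones from above} if for every nonempty open $V\Subset\Omega$, every $z\notin V$ and every $c\geq0$, the maximum of $u-c\,d(z,\cdot)$ over $\overline V$ is attained on $\partial V$.
\end{enumerate}
\end{Def}

A third notion uses the differential expression alone.

\begin{Def}\label{def-visc}
A function $u\in C(\Omega)$ is a \emph{viscosity subsolution} if $\Delta_{X,p}\,\psi(x)\geq f(x)$ whenever $\psi\in C^2$ and $u-\psi$ has a local maximum at $x\in\Omega$.
\end{Def}

\noindent Supersolutions and comparison with cones from below are defined by replacing $(u,f)$ with $(-u,-f)$. A solution is a function that is both a subsolution and a supersolution.

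We consider the following problem. Suppose that the fields satisfy H\"ormander's bracket condition and nothing more. Is the viscosity solution of \eqref{DP} unique, and is it the variational one? We prove that the answer to both questions is yes, for all $2\leq p\leq\infty$.

In the Euclidean case, uniqueness for $p=\infty$ is Jensen's theorem \cite{J}, and the characterization by cones is due to Crandall--Evans--Gariepy \cite{CEG}. For finite $p$ and $f=0$, the equivalence of viscosity and weak solutions was proved by Juutinen--Lindqvist--Manfredi \cite{JLM}. Julin--Juutinen \cite{JJ} found a second proof, based on infimal convolution. The case $p=2$ belongs to the theory of linear degenerate equations, see Ishii \cite{I}.

For $p>2$ and non-Riemannian systems, the known results rely on a special form of the fields. Uniqueness for $p=\infty$ was proved by Bieske in the Heisenberg group \cite{B02} and in Grushin-type spaces \cite{B05}, and by Wang \cite{W} in Carnot groups. Martinet spaces were treated recently by Bieske--Bowen \cite{BB}. For finite $p$, Bieske obtained the equivalence in the Heisenberg group \cite{B06} and in Carnot groups \cite{B12}.

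For general H\"ormander systems one implication is known. Absolute minimizers are viscosity solutions (Wang \cite{W}, after Bieske--Capogna \cite{BC}), and so are continuous weak solutions (see Capogna--Giovannardi--Pinamonti--Verzellesi \cite{CGPV}). Moreover, absolutely minimizing Lipschitz extensions are unique in length spaces, by Peres--Schramm--Sheffield--Wilson \cite{PSSW}. These results do not exclude further viscosity solutions. To the best of our knowledge, that question has remained open for every $2<p\leq\infty$.

The difficulty lies in large gradients. When the variables are doubled with the penalty $\frac j2|x-y|^2$, the operator $\Delta_{X,\infty}$ produces an error of order $j|\xi|^2|x-y|^2$, where $\xi=j(x-y)$. This error tends to zero if $\xi$ stays bounded. However, even a function that is Lipschitz for $d$ is in general only H\"older continuous for the Euclidean distance, so no bound on $\xi$ is available. In a group one can use translations instead, but a general system has no symmetries.

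Misztela \cite{M} analysed the same difficulty for first order equations. He constructed a locally Lipschitz Hamiltonian, with a Lagrangian proportional to $|v|/\varphi$, for which a spurious solution exists beside the value function. Its defect lies on a curve where the slope is infinite and the subdifferential is empty. He also showed that this cannot happen when $\varphi$ is Lipschitz. A velocity can then be transferred to a nearby point with its control $v/\varphi$ unchanged or reduced \cite[Sect.~6]{M}, and this yields the Loewen--Rockafellar condition. Uniqueness thus depends on the possibility of such a transfer, rather than on local regularity of the equation. For vector fields the corresponding condition is
\begin{equation}\label{LC}
\exists\,k>0\;\;\forall\,x,y,\xi\in\R^n\qquad|\sigma(x)\xi-\sigma(y)\xi|\leq k\,|\xi|\,|x-y|.
\tag{LC}
\end{equation}

We use this condition for second order equations in two ways. For $p=\infty$ we penalize the position of the vertex of a cone, and transfer the control of a geodesic to nearby initial points. This classical device of control theory approximates the cone by strict supersolutions with bounded Euclidean gradients. For finite $p$ we use the sup-convolution, as in \cite{I,JJ}, but we do not insert it into the equation. Instead we compute the horizontal flux at the contact point and transfer its components to the base point. The resulting error is a measure, which we estimate by averaging over the parameter of the convolution.

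The theorems are stated in Section \ref{sec-thm} and proved in Sections \ref{sec-flux}--\ref{sec-uni}. In Section \ref{sec-ex} we adapt the example of \cite{M} to show that they fail without \eqref{LC}. The singular range $1<p<2$ is not covered by our method.

\section{Equivalence and uniqueness theorems}\label{sec-thm}

\noindent This section contains the main results. We use two assumptions on the fields:
\begin{enumerate}
\item[(H1)] $X_1,\dots,X_m\in C^1(\R^n,\R^n)$ are bounded and have bounded derivatives;
\item[(H2)] $d(x,y)\to0$ as $y\to x$, for every $x\in\R^n$.
\end{enumerate}
Under (H1) we fix $k$ such that \eqref{LC} holds and $\|\sigma\|\leq k$. Then $|x-y|\leq k\,d(x,y)$. If (H2) also holds, then $d$ is a finite and continuous metric, and the balls $\overline B(x,r)=\{d(x,\cdot)\leq r\}$ are compact. The infimum defining $d$ is attained, by weak compactness of the controls.

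\begin{Th}\label{th-p}
Assume \textnormal{(H1)} and $2\leq p<\infty$. A function $u\in C(\Omega)$ is a viscosity subsolution of $\Delta_{X,p}\,u=f$ if and only if it is a weak subsolution.
\end{Th}

\begin{Th}\label{th-inf}
Assume \textnormal{(H1)--(H2)}. A function $u\in C(\Omega)$ is a viscosity subsolution of $\Delta_{X,\infty}\,u=0$ if and only if it satisfies comparison with cones from above.
\end{Th}

\begin{Th}\label{th-uni}
Assume \textnormal{(H1)--(H2)} and $2\leq p\leq\infty$. Let $u,v\in C(\overline\Omega)$ be a viscosity subsolution and a viscosity supersolution, respectively. If $u\leq v$ on $\partial\Omega$, then $u\leq v$ in $\Omega$.
\end{Th}

\begin{Cor}\label{cor}
Let smooth fields $X_1,\dots,X_m$ satisfy H\"ormander's condition in a neighbourhood of $\overline\Omega$, and let $2\leq p\leq\infty$. Then \eqref{DP} has at most one viscosity solution in $C(\overline\Omega)$.
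\end{Cor}

\begin{proof}
Take a smooth function $0\leq\chi\leq1$ with compact support in that neighbourhood, such that $\chi=1$ near $\overline\Omega$. The fields $\chi X_i$, together with the fields $(1-\chi)\partial_j$, define the same equation in $\Omega$. They satisfy (H1) and H\"ormander's condition on $\R^n$. So (H2) holds by the Chow--Rashevskii theorem, and Theorem \ref{th-uni} applies.
\end{proof}

In particular, for H\"ormander fields and $f=0$, the Harnack inequality of Capogna--Danielli--Garofalo \cite{CDG} applies to viscosity solutions. For $p=\infty$, viscosity solutions are exactly the absolutely minimizing Lipschitz functions, since these are characterized by comparison with cones \cite{CDP,PSSW}. The restriction on $f$ for $p=\infty$ cannot simply be dropped, because uniqueness for sign-changing right-hand sides fails already for the Euclidean normalized equation \cite{PSSW}.

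We shall need the following form of Friedrichs' lemma, in which $\varrho_r$ is a standard mollifier.

\begin{Lem}\label{lem-fr}
Assume \textnormal{(H1)}. If $u\in C(\Omega)$ and $Xu\in L^1_\loc(\Omega)$, then $X(u*\varrho_r)-(Xu)*\varrho_r\to0$ locally uniformly as $r\to0$.
\end{Lem}

\begin{proof}
The $i$-th component of the difference at $x$ equals
\[
\int\big(u(y)-u(x)\big)\,\dv_y\big[\big(X_i(y)-X_i(x)\big)\varrho_r(x-y)\big]\,dy .
\]
The second factor is supported in $\{|y-x|\leq r\}$ and is bounded in $L^1$ independently of $x$ and $r$.
\end{proof}

Hence, if $u$ is continuous and $Xu\in L^p_\loc$ with $p<\infty$, then $X(u*\varrho_r)\to Xu$ in $L^p_\loc$. It follows that $X\chi(u)=\chi'(u)Xu$ for $\chi\in C^1(\R)$. It also follows that \eqref{weak} extends to all continuous $\zeta\geq0$ with compact support and $X\zeta\in L^p$. Finally, a continuous function with $Xu=0$ is constant along horizontal curves in $\Omega$, so under (H2) it is locally constant.

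\section{Transfer of the flux}\label{sec-flux}

\noindent In this section and the next one we assume (H1) and $2\leq p<\infty$. Here we derive a distributional inequality from the viscosity inequality.

Put $a(q)=|q|^{p-2}q$ for $q\in\R^m$. Then $a\in C^1$, and the matrix $a'(q)=(a_{ij}(q))$ is symmetric with $0\leq a'(q)\leq(p-1)|q|^{p-2}I$. We have $\Delta_{X,p}\,\psi=F(x,D\psi,D^2\psi)$, where
\begin{equation}\label{F}
F(x,\xi,M)=\sum_{i,j}a_{ij}(\sigma\xi)\big(MX_i\cdot X_j+(DX_j\,X_i)\cdot\xi\big)+\sum_ia_i(\sigma\xi)\dv X_i
\end{equation}
is a continuous function.

\subsection{The sup-convolution}
Let $u$ be a viscosity subsolution. Fix open sets $V\Subset W\Subset\Omega$ and define
\[
w(x,t)=\max_{y\in\overline W}\Big\{u(y)-\frac{|x-y|^2}{2t}\Big\},\qquad x\in\R^n,\;\;t>0 .
\]
The function $w$ is locally semiconvex in $(x,t)$, and $tw+\frac12|x|^2$ is convex in $x$. Put $\xi=D_xw$. At points of differentiability of $w$ the maximizer $y$ is unique, and
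\begin{equation}\label{HJ}
y=x+t\xi,\qquad \partial_tw=\tfrac12|\xi|^2 .
\end{equation}
For $x\in V$ every maximizer satisfies $|x-y|^2\leq2t\,(u(y)-u(x))$. Thus $|x-y|=O(\sqrt t\,)$, and then $|x-y|^2/t\to0$ by uniform continuity of $u$ on $\overline W$. Also $w(\cdot,t)\geq u$ on $V$, and $w(\cdot,t)\to u$ uniformly on $V$ as $t\to0$.

We work in $Q=V\times\,]0,3\eps[$, with $\eps$ so small that all maximizers lie in $W$. There are numbers $\eta=\eta(\eps)$, tending to zero with $\eps$, such that almost everywhere in $Q$
\begin{equation}\label{eta}
t|\xi|^2+t|\xi|+|f(y)-f(x)|+\sum_i|\dv X_i(y)-\dv X_i(x)|\leq\eta .
\end{equation}
We may assume that $\eta\leq1$. On $Q$ we define
\begin{equation}\label{qZ}
q=\sigma(y)\xi,\qquad Z=\sigma(x)^{\top}a(q),\qquad g=(1+|q|^2)^{(p-2)/2}.
\end{equation}
So $a(q)$ is computed at the contact point $y$, and $Z$ is the horizontal vector at $x$ with the same components. By \eqref{LC} and \eqref{eta},
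\begin{equation}\label{qXw}
|q-Xw|\leq k\,t|\xi|^2\leq k\eta .
\end{equation}

By semiconvexity, $\xi\in BV_\loc(Q)\cap L^\infty_\loc(Q)$. Its derivative is the sum of an absolutely continuous part, a Cantor part and a jump part. The first two form the diffuse part. The jump part is $[\xi]\otimes\nu$ times the measure $\mathcal H^n$ on the jump set $J$. Here $\nu=(\nu_x,\nu_t)$ is the unit normal, $\xi^\pm$ are the one-sided values, and $[\xi]=\xi^+-\xi^-\neq0$.

We use the chain rule in $BV$ \cite[Thm. 3.96]{AFP}. It states that a $C^1$ function $\Phi$ of $(x,t,\xi)$ belongs to $BV_\loc(Q)$. The diffuse part of its derivative is given by the classical formula, evaluated at the approximate limit of $\xi$. The jump part has density $[\Phi]\,\nu$ on $J$. Below $y$ always means $x+t\xi$, so this rule applies to $y$, $q$, $Z$ and $g$. We denote by $\bar\Phi$ the approximate limit of $\Phi$ outside $J$, and the mean $\frac12(\Phi^++\Phi^-)$ on $J$. The bound $t|\xi|^2\leq\eta$ passes to approximate limits and to one-sided values.

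Since $y$ is the $x$-gradient of a function convex in $x$, the measure $D_xy=I+tD_x\xi$ takes values in nonnegative symmetric matrices. Its three parts are mutually singular, so each of them has the same property. We put
\[
\mu=\tr D_xy=n+t\dv_x\xi\geq0,
\]
where functions are identified with their products with the Lebesgue measure. On $J$ the matrix $[\xi]\otimes\nu_x$ is symmetric and nonnegative. From \eqref{HJ} we get $\partial_t\xi=D_x(\frac12|\xi|^2)$, whose jump part reads $[\xi]\,\nu_t=([\xi]\cdot\bar\xi\,)\,\nu_x$. In particular $\nu_x\neq0$. Consequently, $\mathcal H^n$-almost everywhere on $J$,
\begin{equation}\label{RH}
[\xi]=\kappa\,\nu_x\;\text{ with }\;\kappa>0,\qquad \nu_t=\bar\xi\cdot\nu_x .
\end{equation}

\begin{Lem}\label{lem-tr}
In the sense of distributions in $Q$,
\[
\bar g\,\mu=ng+t\big(\dv_x(g\xi)-\partial_tg\big).
\]
\end{Lem}

\begin{proof}
We have to show that $\dv_x(g\xi)-\partial_tg=\bar g\,\dv_x\xi$. Let $\mathcal T$ denote the diffuse part of the derivative $\partial_t-\bar\xi\cdot D_x$. The equation $\partial_t\xi=D_x(\frac12|\xi|^2)$ and the symmetry of $D_x\xi$ give $\mathcal T\xi=0$. Hence $\mathcal Ty=-\xi+\xi+t\,\mathcal T\xi=0$. As $g$ is a $C^1$ function of $(y,\xi)$, we get $\mathcal Tg=0$. Thus the diffuse parts of the two sides agree. On $J$ we use \eqref{RH} and obtain
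\[
[g\xi]\cdot\nu_x-[g]\,\nu_t=[g]\,(\bar\xi\cdot\nu_x-\nu_t)+\bar g\,[\xi]\cdot\nu_x=\bar g\,[\xi]\cdot\nu_x .
\]
So the jump parts agree as well.
\end{proof}

\subsection{The divergence of the transferred flux}
The next estimate is the main step for finite $p$.

\begin{Prop}\label{prop-div}
Let $C_0=2m(p-1)k^2$. Then, as measures in $Q$,
\begin{equation}\label{divZ}
\dv_xZ\;\geq\;f-\eta\,(1+|q|^{p-1})-C_0\,\eta\,\bar g\,\mu .
\end{equation}
\end{Prop}

\begin{proof}
For a nonnegative symmetric matrix $B$ and vectors $v,v'$ we have, by polarization,
\begin{equation}\label{pol}
Bv\cdot v'\geq-\tfrac14B(v-v')\cdot(v-v').
\end{equation}
At a point of approximate continuity of $\xi$ write $a'(q)=\sum_h\lambda_h\,h\otimes h$, where $h$ runs through an orthonormal basis of $\R^m$. Then $\lambda_h\geq0$ and $\sum_h\lambda_h\leq m(p-1)g$. For each of these vectors let $X_h=\sigma^\top h$ and
\[
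e=X_h(y),\qquad\delta=X_h(x)-X_h(y),\qquad\omega=DX_h(y)^{\top}(y-x).
\]
By \eqref{LC} we have $|\delta|,|\omega|\leq k|x-y|$, and $|x-y|^2\leq t\eta$ by \eqref{eta}. So \eqref{pol} gives
\begin{equation}\label{key}
B(z+\delta)\cdot(z+\omega)\geq-k^2\,t\eta\,\tr B\qquad\text{for all }z\in\R^n,\;B\geq0 .
\end{equation}
We verify \eqref{divZ} separately for the three parts of the measures.

\textbf{Case 1.} \emph{The absolutely continuous part.} By Alexandrov's theorem \cite[Sect.~6.4]{EG}, at almost every $(x,t)$ the function $w$ has a second order Taylor expansion, whose Hessian is the density of the absolutely continuous part of $D^2w$. Fix such a point. Let $S$ be the Hessian in $x$, and let $B=I+tS\geq0$. The density of $\mu$ is $\tr B$.

For a fixed $h$ we have $h\cdot q=X_h(y)\cdot\xi$. We differentiate this expression in the direction $X_h(x)=e+\delta$. By the chain rule, the density of $\dv_xZ$ equals
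\begin{equation}\label{dens}
\sum_ia_i(q)\dv X_i(x)+\frac1t\sum_h\lambda_h\,P_h(B),\qquad
P_h(B)=B(e+\delta)\cdot(e+\omega)-(e+\delta)\cdot e .
\end{equation}

Let $\rho>0$, $B_\rho=B+\rho I$ and $R=B_\rho^{-1}$. For small $v\in\R^n$ the definition of $w$ gives
\begin{align*}
u(y+v)&\leq w(x+Rv,t)+\frac{|y-x+v-Rv|^2}{2t}\\
&=u(y)+\xi\cdot v+\frac1{2t}\big(BRv\cdot Rv-2Rv\cdot v+|v|^2\big)+o(|v|^2)\\
&\leq u(y)+\xi\cdot v+\frac1{2t}(I-R)v\cdot v+o(|v|^2).
\end{align*}
Since $u$ is a viscosity subsolution and $F$ is continuous, we have $F(y,\xi,(I-R)/t)\geq f(y)$. By the choice \eqref{qZ}, the matrix $a'(\sigma(y)\xi)$ in this inequality is exactly the matrix $a'(q)$ used in \eqref{dens}. Therefore \eqref{F} yields
\begin{equation}\label{visc}
\sum_ia_i(q)\dv X_i(y)+\frac1t\sum_h\lambda_h\,P'_h\geq f(y),\qquad P'_h=(I-R)e\cdot e+e\cdot\omega .
\end{equation}
For $z=e-Re$ we have $B_\rho(z+\delta)=B_\rho(e+\delta)-e$. Multiplying by $z+\omega=e+\omega-Re$, we obtain the identity
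\[
B_\rho(z+\delta)\cdot(z+\omega)=P_h(B_\rho)-P'_h .
\]
By \eqref{key}, $P'_h\leq P_h(B_\rho)+k^2t\eta\,\tr B_\rho$. We insert this bound in \eqref{visc} and let $\rho\to0$. In view of \eqref{eta}, the density \eqref{dens} is at least
\[
f(x)-\eta\,(1+|q|^{p-1})-m(p-1)k^2\,\eta\,g\,\tr B .
\]

\textbf{Case 2.} \emph{The Cantor part.} Let $\mu^c$ be the Cantor part of $\mu$. The Cantor parts of $D_xy$ and $tD_x\xi$ coincide. They equal $B\mu^c$, with $B\geq0$ and $\tr B=1$. By the chain rule and \eqref{key}, the density of the Cantor part of $\dv_xZ$ with respect to $\mu^c$ is
\[
\frac1t\sum_h\lambda_h\,B(e+\delta)\cdot(e+\omega)\;\geq\;-m(p-1)k^2\,\eta\,\bar g .
\]

\textbf{Case 3.} \emph{The jump part.} By \eqref{RH}, the densities of $\mu$ and $\dv_xZ$ on $J$ are, respectively,
\[
\frac t\kappa\,|[\xi]|^2\qquad\text{and}\qquad\frac1\kappa\,[a(q)]\cdot\sigma(x)[\xi].
\]
We have $[a(q)]=A[q]$, where $A=\int_0^1a'(q^-+s[q])\,ds$ is symmetric and $0\leq A\leq2(p-1)\bar g\,I$. Moreover,
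\[
[q]-\sigma(x)[\xi]=\big(\sigma(y^+)-\sigma(x)\big)[\xi]+\big(\sigma(y^+)-\sigma(y^-)\big)\xi^- .
\]
By \eqref{LC}, the length of this vector is at most $kt(|\xi^+|+|\xi^-|)\,|[\xi]|\leq2k\sqrt{t\eta}\;|[\xi]|$. Hence \eqref{pol} gives
\[
A[q]\cdot\sigma(x)[\xi]\geq-2(p-1)k^2\,\eta\,\bar g\;t\,|[\xi]|^2 .
\]

The three cases together prove \eqref{divZ}.
\end{proof}

\section{The weak solution}\label{sec-weak}

\noindent We now let $\eps\to0$ and prove Theorem \ref{th-p}. We keep the notation of Section \ref{sec-flux}. Constants $C$ do not depend on $\eps$.

\subsection{Averaging over the parameter}
Let $\theta(s)=c\,(s-1)^p(2-s)^p$ on $[1,2]$ and $\theta=0$ elsewhere, with $c$ chosen so that $\int\theta=1$. For a function $G$ on $Q$ we write
\[
\I(G)=\int_1^2\!\!\int_VG(x,\eps s)\,\theta(s)\,dx\,ds .
\]

\begin{Lem}\label{lem-av}
Let $\Psi\in C^1(V\times\R)$ vanish for $x$ outside a compact subset of $V$. Suppose that $\psi=\Psi(x,w)$ is nonnegative on $Q$. Then
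\begin{equation}\label{av}
\I\big(a(q)\cdot X\psi+f\psi\big)\leq C\eta\,\Big\{\sup_Q\psi+\I\big((1+|q|)^p\,\psi\big)+\I\big((1+|q|)^{p-2}\,|\nabla\Psi(x,w)|\big)\Big\},
\end{equation}
where $C$ does not depend on $\Psi$.
\end{Lem}

\begin{proof}
We substitute Lemma \ref{lem-tr} into \eqref{divZ}. The resulting inequality contains only locally bounded functions and their first distributional derivatives. So it may be tested with the compactly supported Lipschitz function $\eps^{-1}\theta(t/\eps)\,\psi$. This gives
\begin{align*}
\I\big(a(q)\cdot X\psi+f\psi\big)\leq{}&\eta\,\I\big((1+|q|^{p-1})\psi\big)+C_0\eta\,\I\big((n+1)g\psi+g\,t(\partial_t\psi-\xi\cdot D_x\psi)\big)\\
&+C_0\eta\int_1^2\!\!\int_V(g\psi)(x,\eps s)\,s\,\theta'(s)\,dx\,ds .
\end{align*}
By \eqref{HJ} and \eqref{eta},
\[
t\,|\partial_t\psi-\xi\cdot D_x\psi|=t\,\big|\tfrac12|\xi|^2\,\partial_w\Psi+\xi\cdot D_x\Psi\big|\leq|\nabla\Psi(x,w)| .
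\]
Furthermore $g\leq(1+|q|)^{p-2}$, and $|\theta'|\leq C\theta^{1-2/p}$ on $]1,2[$. Therefore
\[
g\,|\theta'|\leq C\big((1+|q|)^p\theta\big)^{1-2/p}\leq C\big(1+(1+|q|)^p\theta\big).
\]
These estimates imply \eqref{av}.
\end{proof}

\subsection{Passage to the limit}
We apply Lemma \ref{lem-av} with three choices of $\Psi$.

\begin{proof}[Proof of Theorem \ref{th-p}]
Let $u$ be a viscosity subsolution. Fix $\zeta\in C_c^\infty(V)$ with $0\leq\zeta\leq1$.

\textbf{Step 1.} Take $\psi=\zeta^p\,(w-\min_{\overline W}u)$. Then $0\leq\psi\leq C\zeta^p$ and $|\nabla\Psi(x,w)|\leq C\zeta^{p-1}$. By \eqref{qXw},
\[
a(q)\cdot X\psi\geq\zeta^p|q|^p-C\zeta^{p-1}|q|^{p-1}.
\]
Thus \eqref{av} yields
\[
\I(\zeta^p|q|^p)\leq C+C\,\I(\zeta^{p-1}|q|^{p-1})+C\eta\,\I(\zeta^p|q|^p).
\]
The left-hand side is finite, so Young's inequality gives $\I(\zeta^p|q|^p)\leq C$ for small $\eps$.

Since $\zeta$ is arbitrary, the functions $q(x,\eps s)$ and $Xw(x,\eps s)$ are bounded in $L^p(K\times\,]1,2[,\,\theta\,dx\,ds)$ for every compact $K\subset V$. We know that $w(x,\eps s)\to u(x)$ uniformly. Hence $Xu\in L^p_\loc(V)$, and by \eqref{qXw} both functions converge weakly to $Xu$ in these spaces. Moreover, for each fixed $\Psi$ the right-hand side of \eqref{av} tends to zero as $\eps\to0$.

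\textbf{Step 2.} Let $\tau>0$ and $K=\operatorname{supp}\zeta$. By Lemma \ref{lem-fr} there is a smooth function $v$ such that $|v-u|\leq\tau$ on $K$ and $\|Xv-Xu\|_{L^p(K)}\leq\tau$. Take $\psi=\zeta\,(w-v+\tau)$. For small $\eps$ we have $0\leq w-v+\tau\leq3\tau$ when $x\in K$. So \eqref{av} and Step 1 give
\[
\limsup_{\eps\to0}\;\I\big(\zeta\,a(q)\cdot(Xw-Xv)\big)\leq C\tau,
\]
with $C$ independent of $\tau$. We replace $Xw$ by $q$ and $Xv$ by $Xu$, and then let $\tau\to0$. This shows that $\limsup_{\eps\to0}\I(\zeta\,a(q)\cdot(q-Xu))\leq0$. On the other hand, $\I(\zeta\,a(Xu)\cdot(q-Xu))\to0$ by weak convergence. Since
\begin{equation}\label{mon}
(a(q)-a(q'))\cdot(q-q')\geq2^{2-p}|q-q'|^p\qquad\text{for all }q,q'\in\R^m,
\end{equation}
we conclude that $\I(\zeta\,|q-Xu|^p)\to0$. Hence the convergence of $q$ in Step 1 is strong.

\textbf{Step 3.} Take $\psi=\zeta$. By Step 2 we can pass to the limit in \eqref{av}, and we obtain \eqref{weak}. As $V$ is arbitrary, $u$ is a weak subsolution.

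\textbf{Step 4.} The converse is standard. Let $u$ be a weak subsolution, and suppose that $u-\psi$ has a local maximum at $x$, where $\psi\in C^2$ and $\Delta_{X,p}\,\psi(x)<f(x)$. We may assume that the maximum is strict and equal to zero. Choose a small Euclidean ball $U$ around $x$ and $\tau>0$ such that $\Delta_{X,p}\,\psi<f$ in $U$ and $u-\psi<-\tau$ on $\partial U$. Let $\chi\in C^1(\R)$ vanish on $]-\infty,-\tau]$ and satisfy $\chi'>0$ elsewhere. Testing \eqref{weak} with $\chi(u-\psi)$, extended by zero outside $U$, we get
\[
\int_U\chi'(u-\psi)\,\big(a(Xu)-a(X\psi)\big)\cdot(Xu-X\psi)\,dx\leq\int_U(\Delta_{X,p}\,\psi-f)\,\chi(u-\psi)\,dx<0 .
\]
This contradicts \eqref{mon}.
\end{proof}

\section{Comparison with cones}\label{sec-cones}

\noindent In this section we assume (H1)--(H2) and prove Theorem \ref{th-inf}. A Carnot--Carath\'eodory cone need not admit a smooth upper test function at a given point. So it cannot be used directly in Definition \ref{def-visc}, and we first approximate it.

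For $\psi\in C^2$ we write $N=|X\psi|$. Where $N>0$, the functions $N$ and $\nu=X\psi/N$ are of class $C^1$, and
\begin{equation}\label{N}
\Delta_{X,\infty}\,\psi=N^2\;\nu\cdot XN .
\end{equation}

\subsection{Approximation of cones}
Let $V$ be a bounded open set, $z\notin\overline V$, and $R=\max_{\overline V}d(z,\cdot)$. For $c,\kappa,\lambda>0$ define
\[
\phi(r)=\frac c\kappa\log(1+\kappa r),\qquad
K_\lambda(x)=\min_{y\in\R^n}\big\{\phi(d(x,y))+\lambda|y-z|\big\}.
\]
Since $\phi'>0$ and $\phi''<0$, there is $\gamma_0>0$ such that $(\phi')^2\phi''\leq-\gamma_0$ on $[0,R]$.

\begin{Prop}\label{prop-cone}
The functions $K_\lambda$ have the following properties:
\begin{enumerate}
\item[\textbf{\textup{(i)}}] $K_\lambda\to\phi(d(z,\cdot))$ uniformly on $\overline V$ as $\lambda\to\infty$;
\item[\textbf{\textup{(ii)}}] $|K_\lambda(x)-K_\lambda(x')|\leq\lambda e^{kR}\,|x-x'|$ for all $x,x'\in\overline V$;
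\item[\textbf{\textup{(iii)}}] for large $\lambda$, if $\psi\in C^2$ and $K_\lambda-\psi$ has a local minimum at $x\in V$, then $\Delta_{X,\infty}\,\psi(x)\leq-\gamma_0$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix $x\in\overline V$ and a minimizer $y$, and put $T=d(x,y)$. Comparing $y$ with the competitor $z$, we get $T\leq R$ and $|y-z|\leq\phi(R)/\lambda$. In particular $T>0$ for large $\lambda$, independently of $x$. We also have
\[
0\leq\phi(d(z,x))-K_\lambda(x)\leq c\,d(y,z),
\]
so (i) follows from (H2).

Let $\gamma:[0,T]\to\R^n$ be a horizontal curve from $x$ to $y$, with control $h$. The same control steers $x'$ to a point $y'$ with $d(x',y')\leq T$. By \eqref{LC} and Gronwall's inequality, $|y'-y|\leq e^{kR}|x'-x|$. Using $y'$ as a competitor for $K_\lambda(x')$, and then exchanging $x$ and $x'$, we obtain (ii).

In the situation of (iii) we have, for $x'$ near $x$,
\begin{equation}\label{touch}
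\psi(x')-\psi(x)\leq\phi(d(x',y))-\phi(T).
\end{equation}
On any horizontal curve issuing from $x$, the distance to $y$ at time $s$ is at most $T+s$. Taking constant controls, we deduce that $N(x)\leq\phi'(T)$. On the curve $\gamma$ this distance is at most $T-s$. So for small $s>0$ the inequality \eqref{touch} gives
\begin{equation}\label{geo}
\phi(T)-\phi(T-s)\leq-\int_0^sh\cdot X\psi(\gamma)\,d\tau\leq\int_0^sN(\gamma)\,d\tau .
\end{equation}
Divide the first inequality by $s$ and let $s\to0$. Since $|h|\leq1$, it follows that $N(x)=\phi'(T)>0$ and $\frac1s\int_0^sh\,d\tau\to-\nu(x)$. Therefore, with $\ell=(\nu\cdot XN)(x)$,
\[
N(\gamma(s))=N(x)+\int_0^sh\cdot XN(\gamma)\,d\tau=\phi'(T)-\ell s+o(s).
\]
Comparing the terms of order $s^2$ at the two ends of \eqref{geo}, we find $\ell\leq\phi''(T)$. Now (iii) follows from \eqref{N}.
\end{proof}

\subsection{The characterization}
We write $u^r(x)=\max_{\overline B(x,r)}u$. If $u$ satisfies comparison with cones from above and $\overline B(x,2r)\subset\Omega$, then
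\begin{equation}\label{conv}
2u^r(x)\leq u(x)+u^{2r}(x).
\end{equation}
To see this, apply Definition \ref{def-var}(ii) with $V=\{0<d(x,\cdot)<2r\}$, $z=x$ and $c=(u^{2r}(x)-u(x))/(2r)$.

\begin{proof}[Proof of Theorem \ref{th-inf}]
\textbf{Step 1.} Let $u$ be a viscosity subsolution, and suppose that comparison fails for some $V$, $z$ and $c$. We may assume that $c>0$. For small $\kappa$, the maximum of $u-\phi(d(z,\cdot))$ over $\overline V$ is still larger than its maximum over $\partial V$. Replacing $V$ with a suitable superlevel set of this function in $V$, we may also assume that $z\notin\overline V$. By Proposition \ref{prop-cone} we can fix $\lambda$ such that (iii) holds and
\[
\max_{\overline V}\,(u-K_\lambda)>\max_{\partial V}\,(u-K_\lambda).
\]

Let $(x_j,y_j)$ maximize $u(x)-K_\lambda(y)-\frac j2|x-y|^2$ over $\overline V\times\overline V$, and put $\xi_j=j(x_j-y_j)$. Comparison with the pair $(x_j,x_j)$ and property (ii) give
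\[
|\xi_j|\leq2\lambda e^{kR}.
\]
In particular $|x_j-y_j|=O(1/j)$, and $x_j,y_j\in V$ for large $j$. By the theorem on sums \cite[Thm. 3.2]{CIL} there are symmetric matrices $M_j,M'_j$ such that $(\xi_j,M_j)\in\overline J^{2,+}u(x_j)$, $(\xi_j,M'_j)\in\overline J^{2,-}K_\lambda(y_j)$, and
\[
M_jv\cdot v-M'_jv'\cdot v'\leq3j\,|v-v'|^2\qquad\text{for all }v,v'\in\R^n .
\]
The operator has the form $\Delta_{X,\infty}\,\psi=D^2\psi\,b\cdot b+G$, where $b$ and $G$ are evaluated at $(x,D\psi)$. Here $b(x,\xi)=\sigma(x)^\top\sigma(x)\xi$, and $G$ is continuous. The subsolution property and (iii) imply
\[
\gamma_0\leq3j\,|b(x_j,\xi_j)-b(y_j,\xi_j)|^2+G(x_j,\xi_j)-G(y_j,\xi_j).
\]
Since the vectors $\xi_j$ are bounded, the first term is $O(1/j)$ and the remaining difference tends to zero. This is a contradiction.

\textbf{Step 2.} Conversely, let $u$ satisfy comparison with cones from above. Let $\psi\in C^2$ satisfy $\psi\geq u$ near $x$ and $\psi(x)=u(x)$. If $N(x)=0$, then $\Delta_{X,\infty}\,\psi(x)=0$. So we assume that $N(x)>0$ and show that $\ell=(\nu\cdot XN)(x)\geq0$.

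Let $y$ be the point reached from $x$ at a small time $r$ by the horizontal curve with the feedback control $-\nu$. At time $s$ on this curve we have $N=N(y)+\ell(r-s)+o(r)$. Hence
\[
\psi(x)-\psi(y)=rN(y)+\tfrac12\ell r^2+o(r^2).
\]
Since $u^r(y)\geq u(x)$, the inequality \eqref{conv} at $y$ provides a point $y'\in\overline B(y,2r)$ with $2\psi(x)\leq\psi(y)+\psi(y')$. Let $\gamma:[0,2r]\to\R^n$ be a horizontal curve from $y$ to $y'$, with control $h$. Then
\begin{equation}\label{back}
2rN(y)+\ell r^2+o(r^2)\leq\int_0^{2r}h\cdot X\psi(\gamma)\,ds\leq\int_0^{2r}N(\gamma)\,ds .
\end{equation}
The first inequality gives $\int_0^{2r}(1-h\cdot\nu(x))\,ds=o(r)$. As $|h-\nu(x)|^2\leq2(1-h\cdot\nu(x))$, we get $\int_0^{2r}|h-\nu(x)|\,ds=o(r)$. Consequently $N(\gamma(s))=N(y)+\ell s+o(r)$, uniformly in $s$. So the last integral in \eqref{back} equals $2rN(y)+2\ell r^2+o(r^2)$, and $\ell\geq0$.
\end{proof}

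\section{Uniqueness}\label{sec-uni}

\noindent Theorems \ref{th-p} and \ref{th-inf} reduce Theorem \ref{th-uni} to comparison for variational solutions. We include the arguments for completeness. The one for $p=\infty$ is due to Armstrong--Smart \cite{AS}.

\begin{proof}[Proof of Theorem \ref{th-uni}]
We consider two cases.

\textbf{Case 1.} Let $p<\infty$. By Theorem \ref{th-p}, $u$ is a weak subsolution and $v$ is a weak supersolution. Let $\tau>0$, and let $\chi\in C^1(\R)$ vanish on $]-\infty,\tau]$ and satisfy $\chi'>0$ elsewhere. The function $\zeta=\chi(u-v)$ has compact support in $\Omega$. Testing both inequalities with $\zeta$, we get
\[
\int_\Omega\chi'(u-v)\,\big(a(Xu)-a(Xv)\big)\cdot(Xu-Xv)\,dx\leq0 .
\]
By \eqref{mon}, $X\zeta=0$. Hence $\zeta$ is locally constant, and since its support is compact, $\zeta=0$. Thus $u\leq v+\tau$ for every $\tau>0$.

\textbf{Case 2.} Let $p=\infty$. On $\Omega_r=\{x:\overline B(x,r)\subset\Omega\}$ consider $u^r$ and $v_r=-(-v)^r$. These functions are continuous, because $d$ is a geodesic distance. For $x\in\Omega_{2r}$ put
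\[
S^+G(x)=\max_{\overline B(x,r)}G-G(x),\qquad S^-G(x)=G(x)-\min_{\overline B(x,r)}G .
\]
On $\overline B(x,r)$ we have $u^r\geq u(x)$, and the maximum of $u^r$ equals $u^{2r}(x)$. The same applies to $-v$. So Theorem \ref{th-inf} and \eqref{conv} give
\begin{equation}\label{disc}
S^-u^r\leq S^+u^r,\qquad S^+v_r\leq S^-v_r\qquad\text{in }\Omega_{2r}.
\end{equation}

We claim that $u^r-v_r$ has the same supremum over $\Omega_r$ and over $\Omega_r\setminus\Omega_{2r}$. Otherwise its maximum points form a nonempty compact set $E\subset\Omega_{2r}$. Let $E'$ be the set of maximum points of $u^r$ on $E$, and let $x\in E'$. Since $x\in E$, we have $S^+u^r\leq S^+v_r$ and $S^-v_r\leq S^-u^r$ at $x$. Together with \eqref{disc}, this shows that the four numbers are equal.

It follows that a maximum point of $u^r$ on $\overline B(x,r)$ belongs to $E$. By the choice of $x$, the four numbers vanish. Thus $u^r$ and $v_r$ are constant on $\overline B(x,r)$. The nonempty compact set $E'$ is therefore open in $\R^n$, which is impossible. This proves the claim.

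For $x\in\Omega$ and small $r$ we now have $u(x)-v(x)\leq\sup_{\Omega_r\setminus\Omega_{2r}}(u^r-v_r)$. As $r\to0$, the upper limit of the right-hand side is at most $\max_{\partial\Omega}(u-v)\leq0$.
\end{proof}

\section{Regularity of vector fields}\label{sec-ex}

\noindent Finally, we show that the assumption on the fields cannot be replaced by regularity of the coefficients of the equation. The example is a second order version of the one in \cite{M}. The cost $|v|/\varphi$ has an integrable singularity, and the defect of the spurious solutions lies where their slope is infinite.

Let $2<p\leq\infty$, and let $p'$ be the conjugate exponent. Take $n=m=1$, $\Omega=\,]-1,1[$ and
\[
X=\varphi(x)\frac d{dx},\qquad\varphi(x)=|x|^\beta,\qquad\frac12\leq\beta<\frac1{p'} .
\]
Then $d(x,y)=\big|\int_x^y ds/\varphi(s)\big|$, so (H2) holds, while \eqref{LC} fails. The operators are
\[
\Delta_{X,p}\,u=|u'|^{p-2}\big((p-1)\varphi^pu''+(\varphi^p)'u'\big),\qquad
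\Delta_{X,\infty}\,u=(u')^2\big(\varphi^4u''+\tfrac14(\varphi^4)'u'\big),
\]
and their coefficients are continuous. For $\beta=\frac12$ and $p=4$ or $p=\infty$ they are polynomials:
\[
\Delta_{X,4}\,u=3x^2(u')^2u''+2x(u')^3,\qquad\Delta_{X,\infty}\,u=x^2(u')^2u''+\tfrac12x(u')^3 .
\]

\begin{Prop}
Let $\alpha=1-\beta p'$. For every $c\in\,]-1,1[$ the function
\[
U_c(x)=\left\{
\begin{array}{lll}
c+(1-c)\,x^\alpha & \text{if} & x\geq0,\\[1mm]
c-(1+c)\,|x|^\alpha & \text{if} & x<0
\end{array}\right.
\]
is a viscosity solution of $\Delta_{X,p}\,u=0$ with $u(\pm1)=\pm1$.
\end{Prop}

\begin{proof}
Since $0<\alpha<1$, the function $U_c$ is continuous. It has the required boundary values.

\textbf{Case 1.} Let $x\neq0$. For finite $p$ the flux $\varphi^p|U_c'|^{p-2}U_c'$ is constant near $x$. For $p=\infty$ the same is true of $\varphi U_c'$. So the equation holds classically at $x$.

\textbf{Case 2.} Let $x=0$. Both one-sided derivatives of $U_c$ equal $+\infty$. Hence no $C^2$ function touches $U_c$ at this point from above or from below, and there is nothing to verify.
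\end{proof}

For $c\neq0$ the constants in Case 1 are different on the two sides of the origin, so $U_c$ is not a variational solution. Thus all three theorems of Section \ref{sec-thm} fail for this field. When $p=\infty$, its H\"older exponent $\beta$ may be taken arbitrarily close to one.

\begin{Rem}
For $1<p<2$ the matrix $a'(q)$ is unbounded near $q=0$, and $q=\sigma(y)\xi$ may vanish while $\xi\neq0$. The error term in Proposition \ref{prop-div} is then not controlled by the energy. We do not know whether Theorem \ref{th-p} holds in that range for general H\"ormander systems.
\end{Rem}

\end{document}
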